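# Combable groups have cohomology of one fixed polynomial degree: the threshold is the asymptotic rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meyer proved that cochains of polynomial growth compute the cohomology of a combable group. The degrees of the polynomials in his argument increase with the cohomological degree. We prove that cochains of one fixed growth degree $k$ compute the cohomology, in all degrees and with all isometric coefficients, if and only if $k$ exceeds the asymptotic rank of the group. The main step is a filling inequality at and above the rank that is linear up to a power of a logarithm. It gives Gromov's isoperimetric gap conjecture, up to that factor, for the homological filling functions of all CAT(0) groups, and it also holds for automatic groups. Finally, we show that the growth hypothesis on the combing in Meyer's theorem cannot be dropped.

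## 1. Introduction

### Definitions

Let $G$ be an infinite finitely generated group with word metric $d$ and word length $|g|$. A *module* is a real normed space $V$ with a linear isometric $G$-action. An *$n$-cochain* is an equivariant map $\phi\colon G^{n+1}\to V$. For real $k\ge0$, it has *growth $k$* if, for some $C$,
$$\|\phi(x_0,\dots,x_n)\|\le C\,(1+\operatorname{diam}\{x_0,\dots,x_n\})^k .$$
These cochains form a subcomplex, whose cohomology we denote by $H^*_{(k)}(G;V)$. Their union over $k$ is the complex of polynomially bounded cochains, so $H^*_{\rm pol}=\varinjlim_k H^*_{(k)}$. (Meyer [Me] filters the same union differently, by the growth in each variable.)

A *combing* is a sequence of maps $f_t\colon G\to G$, $t\in\mathbb N$, such that $f_0\equiv e$, each path $t\mapsto f_t(g)$ is eventually equal to $g$, and
$$d(f_t(g),f_{t'}(g'))\le L\,(d(g,g')+|t-t'|)$$
for some $L\ge1$. A *move* of a path is a step $t\to t+1$ at which its value changes. As in [Me], the combing has *order $m\ge1$* if the path to $g$ has $O((1+|g|)^m)$ moves.

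The combing is *linear-time* if $f_t(g)=g$ for all $t\ge C(1+|g|)$. Groups that are combable in the sense of Epstein et al. [E], the groups of Meyer's title, have linear-time combings. They include automatic groups and CAT(0) groups.

The *asymptotic rank* $\nu\in\{1,2,\dots,\infty\}$ is the supremum of the $n$ with the following property. There is $\Lambda$ such that for every $N$ there are $R\ge N$ and $\varphi\colon\{0,\dots,N\}^n\to G$ with
$$R|u-v|\le d(\varphi u,\varphi v)\le\Lambda R|u-v|. \tag{1}$$
Equivalently, some asymptotic cone of $G$ contains a bi-Lipschitz $n$-cube. By Lebesgue's density theorem this agrees with the definition in [W]. For a CAT(0) group, $\nu$ is the maximal dimension of a flat [Kl].

### Previous results

Meyer [Me] proved that $H^*_{\rm pol}(G;\mathbb R)\cong H^*(G;\mathbb R)$ if $G$ has a combing of finite order; see also the independent work of Ogle [O]. The isomorphism has been extended to general coefficients, to asynchronous combings, and to groups of type $F_\infty$ with polynomial filling functions [O, JR, JOR, BS].

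López Neumann and Paucar [LP] give a quantitative version. For CAT(0) groups their exponents are $n$ for $n$-cocycles and $2n^2-2n$ for primitives. For hyperbolic groups, Mineyev [Mi] proved that all classes of degree at least two are bounded.

Gromov [G, §6.B₂] conjectured that, in a proper cocompact CAT(0) space, cycles of dimension $q\ge\nu$ and mass $M$ have fillings of mass $O(M)$. The following is known.

- Wenger [W] proved the bound $o(M^{1+1/q})$. Goldhirsh and Lang [GL] proved a linear bound for cycles of controlled density.
- In CAT(0) spaces of rank two, the bound $M^{1+\delta}$ holds for 2-spheres [DLPS]. It holds for all cycles if the asymptotic Nagata dimension is finite [LSU]. The latter paper also controls the volume of minimizing simplices in rank two, and asks whether the dimension hypothesis can be discarded.
- Peteranderl [P] proved the linear bound in every rank for CAT(0) spaces of finite asymptotic Nagata dimension.
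- Stadler [St] constructed non-cocompact CAT(0) spaces in which the linear bound fails.

### New results

**Theorem A.** *Let $G$ have a linear-time combing and asymptotic rank $\nu$.*

1. *If $k>\nu$, then $H^n_{(k)}(G;V)\to H^n(G;V)$ is an isomorphism for every $n$ and every module $V$.*
2. *Let $V=\ell^\infty(G\times\mathbb N)$ and let $1\le n\le\nu$ be an integer. Then $H^n_{(k)}(G;V)\to H^n(G;V)$ is not surjective for $k<n$, and $H^{n+1}_{(n)}(G;V)\to H^{n+1}(G;V)$ is not injective.*

*Thus cochains of growth $k$ compute the cohomology with all coefficients if and only if $k>\nu$.*

So a single exponent works in all degrees, and nothing is lost in passing to primitives. For example, for a cocompact lattice in $\mathrm{SL}_d(\mathbb R)$ the condition is $k>d-1$, whereas the virtual cohomological dimension is $d(d+1)/2-1$.

Combable groups are of type $F_\infty$ (see [E, JOR]). Let $W$ be a contractible free $G$-CW complex with finitely many orbits of cells in each dimension.

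**Theorem B.** *Let $G$ have a linear-time combing and asymptotic rank $\nu<\infty$. For $q\ge\nu$ and $\varepsilon>0$ there is $C$ such that every integral cellular $q$-cycle in $W$ of $\ell^1$-norm $M$ bounds an integral chain of $\ell^1$-norm at most*
$$C\,M\,\bigl(\log(2+M)\bigr)^{\nu+\varepsilon}.$$

No hypothesis on Nagata dimension, curvature or density is needed. We do not prove the linear bound conjectured by Gromov.

The last theorem treats slower combings. Its first part contains Meyer's isomorphism for all combings of finite order.

**Theorem C.**

1. *Let $G$ have a combing of order $m$. Every class in $H^n(G;V)$ has a representative of growth $mn$. Every $n$-coboundary of growth $k>n-1$ has a primitive of growth $k+(m-1)(n-1)$.*
2. *There is a lattice $\Gamma$ in $\mathrm{Sol}$ that has a combing, with paths of exponential length, and for which $H^2_{\rm pol}(\Gamma;\mathbb R)\to H^2(\Gamma;\mathbb R)$ is not surjective.*

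The exponent $mn$ is the familiar coning estimate; the point of (1) is the bound on primitives. We do not claim that this bound is optimal for $m>1$. The cohomology class in (2) is Gromov's example (see [JOR]); our contribution is the combing.

### Method

The combing subdivides an $n$-simplex of diameter $r$ into about $(r/s)^n$ simplices of diameter about $s$ (§3). Above the rank, metric differentiation lowers the exponent $n$ slightly (§4). A random coarsening argument turns any such saving into an almost linear filling inequality (§5). That inequality in turn lowers the exponent to $\nu+\varepsilon$ in all degrees (§6).

The prism homotopies are those of [Me]. The use of metric differentiation to detect rank follows [Kl, W]. Sums of approximations over dyadic scales appear in Young's work [Y]. The absorption step in §5 is in the spirit of Gromov's subquadratic gap theorem and of the self-improvement in [P]. The random maps come from the clustering algorithm of Miller, Peng and Xu, as analysed in [MPVX].

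## 2. Chains

"Dyadic" means belonging to $\{1,2,4,\dots\}$, and sums over scales run over dyadic numbers. The letter $C$ denotes constants that may change from line to line. They may depend on the degree, but never on a simplex, a chain or a scale.

For a metric space $X$, let $\mathcal B_q(X)=\mathbb Z[X^{q+1}]$, with the usual boundary $\partial=\sum(-1)^i\partial_i$. Its basis elements are called simplices. Let $\mathcal C_q(X)$ be the quotient group of *oriented* chains. In it, a tuple with a repeated entry is zero, and permuting a tuple multiplies it by the sign. Write $[\,\cdot\,]$ for the quotient map. Both complexes are exact in positive degrees. We omit $X$ when $X=G$.

The *mass* $|c|$ of a chain is its $\ell^1$-norm. Its *mesh* is the largest diameter of one of its simplices. Fix a total order on $G$. Listing vertices in increasing order gives a chain map $\iota\colon\mathcal C\to\mathcal B$ that preserves mass and mesh and satisfies $[\iota c]=c$.

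**Reordering.** Let $\Pi$ be either $\iota[\,\cdot\,]$ or the alternation operator on $\mathcal B\otimes\mathbb R$. Put $\eta=0$ in degree zero and
$$\eta\tau=x_0*(\tau-\Pi\tau-\eta\partial\tau),$$
where $x_0*$ prepends the first vertex of $\tau$. Then $1-\Pi=\partial\eta+\eta\partial$. The chain $\eta\tau$ uses only vertices of $\tau$ and has mass bounded in terms of the degree.

For alternation, $\eta$ is equivariant. Hence a cocycle differs from its alternation by a coboundary, and the primitive has growth $k$ if the cocycle does. We may therefore work with alternating cochains, which are functions on $\mathcal C$.

**Prisms.** For maps $g,g'\colon Y\to X$ put
$$P(g,g')(y_0,\dots,y_q)=\sum_{i=0}^q(-1)^i(gy_0,\dots,gy_i,g'y_i,\dots,g'y_q).$$
Then $\partial P+P\partial=g'_*-g_*$.

**Cubes.** The standard triangulation of $[0,T]^q$ is the chain
$$D^q_T=\sum_{a\in\{0,\dots,T-1\}^q}\ \sum_{\pi\in\mathfrak S_q}\operatorname{sgn}(\pi)\,(a,\ a+e_{\pi(1)},\ \dots,\ a+e_{\pi(1)}+\dots+e_{\pi(q)}).$$
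If $\epsilon_{i,c}$ inserts $c$ as the $i$th coordinate, then
$$\partial D_T^q=\sum_{i=1}^q(-1)^{i-1}\bigl((\epsilon_{i,T})_*-(\epsilon_{i,0})_*\bigr)D_T^{q-1}. \tag{2}$$

Suppose $s$ divides $T$, and let $\lambda_s$ round each coordinate up to a multiple of $s$. Only unit cubes whose corner $a$ lies in $s\mathbb Z^q$ survive this rounding. Hence
$$[(\lambda_s)_*D^q_T]\ \text{ is the dilate of }\ [D^q_{T/s}]\ \text{ by the factor } s. \tag{3}$$

When the dimension $n$ is fixed, $E_K$ denotes $D^n_K$ rescaled to $[0,1]^n$. It has mass $n!K^n$ and mesh $\sqrt n/K$, and $|\partial E_K|\le 2\,n!K^{n-1}$.

**Lemma 1.** *Given $p\ge1$ and $b$, there is $C$ such that every cycle $z\in\mathcal B_p(\mathbb Z^p)$ of mesh at most $b$ bounds a chain of mesh at most $C$ and mass at most $C|z|$.*

*Proof.* Both $\mathcal B(\mathbb Z^p)$ and the cubical chain complex of $\mathbb R^p$ are free $\mathbb Z[\mathbb Z^p]$-resolutions of $\mathbb Z$. Choose equivariant chain maps $\alpha$ to the cubical complex and $\beta$ back, and an equivariant homotopy $\gamma$ with $1-\beta\alpha=\partial\gamma+\gamma\partial$. A finite cubical $p$-cycle in $\mathbb R^p$ is zero. So $\alpha z=0$ and $z=\partial\gamma z$. The bounds follow because there are finitely many orbits of $p$-simplices of diameter at most $b$. ∎

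## 3. Subdivision at every scale

A *subdivision system* consists of equivariant chain maps $S_s\colon\mathcal B_*\to\mathcal C_*$ and equivariant homomorphisms $h_s\colon\mathcal B_*\to\mathcal C_{*+1}$, for dyadic $s$, with the following properties. In each degree there is a constant $A\ge1$ such that, for simplices $\tau$ of that degree:

- **(S1)** $\partial h_s\tau+h_s\partial\tau=S_{2s}\tau-S_s\tau$.
- **(S2)** $S_s\tau=[\tau]$ and $h_s\tau=0$ if $s\ge A\operatorname{diam}\tau$.
- **(S3)** $S_s\tau$ and $h_s\tau$ have mesh at most $As$.

**Proposition 2.** *Let $G$ have a combing of order $m$. There are equivariant chain maps $S_s$ and equivariant maps $h_s$ satisfying* (S1), *and constants $A=A(q)$, such that for every $q$-simplex $\tau$ of diameter $r$:*

- *$S_s\tau=[\tau]$ and $h_s\tau=0$ if $s\ge Ar^m$;*
- *$S_s\tau$ and $h_s\tau$ have mesh at most $A\min(s,r)$ and mass at most $A(1+r^m/s)^q$.*

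*In particular, for $m=1$ these maps form a subdivision system.*

*Proof.* Replace the path to $e$ by the constant path and enlarge $L$. We may then assume that the path to $g$ has at most $L|g|^m$ moves. In the linear-time case we take $m=1$ and may assume that $f_t(g)=g$ for $t\ge L|g|$. Put $f^x_t(y)=xf_t(x^{-1}y)$. This is a path from $x$ to $y$ that stays within $Ld(x,y)$ of $x$.

Define a coarser path $f^{x,s}_t(y)$ as follows. In the linear-time case, let $f^{x,s}_t=f^x_{s\lceil t/s\rceil}$. Otherwise, follow $f^x_t(y)$ but update the position only at every $s$th move and at the last move. In both cases the new path has these properties:

- It goes from $x$ to $y$ through points of the old path, with at most $\lceil Ld(x,y)^m/s\rceil$ moves.
- It satisfies $d(f^{x,s}_t(y),f^x_t(y))\le Ls$.
- If $s\ge Ld(x,y)^m$, it takes only the values $x,y$ and coincides with $f_t^{x,2s}(y)$.

For $\tau=(x_0,\dots,x_q)$ define $\sigma^s_\tau\colon\mathbb N^q\to G$ by
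$$\sigma^s_\tau(t_1,\dots,t_q)=f^{x_0,s}_{t_1}\circ\dots\circ f^{x_{q-1},s}_{t_q}(x_q),$$
and put $\sigma_\tau=\sigma^1_\tau$. Induction on $q$ shows that all intermediate points of this composition lie within $Cr$ of $x_0$, that $\sigma_\tau$ is $C$-Lipschitz, and that $d(\sigma^s_\tau,\sigma_\tau)\le Cs$.

Choose $T$ so large that the finitely many paths involved have stopped by time $T$, and set
$$S_s\tau=[(\sigma^s_\tau)_*D^q_T],\qquad h_s\tau=[P(\sigma^s_\tau,\sigma^{2s}_\tau)D^q_T].$$
For each $i$, every simplex of $D^q_T$ has two consecutive vertices differing by $e_i$. Every resulting term of $S_s\tau$ or $h_s\tau$ contains the images of these two vertices under one and the same map. The term vanishes if those images agree. In particular, the definitions do not depend on $T$. Equivariance and the mesh bound are clear.

For $1\le i\le q$, the restriction of $\sigma^s_\tau$ to the face $t_i=T$ is $\sigma^s_{\partial_{i-1}\tau}$. Its restriction to $t_q=0$ is $\sigma^s_{\partial_q\tau}$. Its restriction to $t_i=0$ for $i<q$ is independent of $t_q$, so that face contributes nothing, also to prisms. Now (2) and the prism identity show that $S_s$ is a chain map and that (S1) holds.

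To bound the mass, fix the permutation $\pi$ and, for $h_s$, the index in the prism sum. In a nonzero term with corner $a$, each step $a_i\to a_i+1$ must be a move of a path $f^{x_{i-1},s'}_t(y)$. Here $s'\in\{s,2s\}$ is determined by the fixed data, and $y$ by the fixed data and $a_{i+1},\dots,a_q$. Choosing $a_q,\dots,a_1$ in this order leaves at most $C(1+r^m/s)$ possibilities at each step.

Finally, let $s\ge Ar^m$ with $A$ large. Then $\sigma^s_\tau=\sigma^{2s}_\tau$, so $h_s\tau=0$. Also $\sigma^s_\tau$ takes values among the vertices of $\tau$. For $q=0$ we have $S_s\tau=[\tau]$ by definition. For $q\ge1$, induction shows that $S_s\tau-[\tau]$ is an oriented $q$-cycle on at most $q+1$ points, so it is zero. ∎

**Proof of Theorem C(1).** Put $h=\sum_sh_s$, a finite sum on each simplex. Then $[\tau]-S_1\tau=\partial h\tau+h\partial\tau$. For an alternating $n$-cocycle $\phi$ this gives
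$$\phi=\phi S_1+\delta(\phi h). \tag{4}$$
If $\phi=\delta\psi$, we may take $\psi$ alternating, and then
$$\phi=\delta(\psi S_1+\phi h). \tag{5}$$

Every cochain is bounded on simplices of bounded diameter, since these form finitely many orbits. So $\phi S_1$ has growth $mn$, and $\psi S_1$ has growth $mq$, where $q=n-1$.

Suppose $\phi$ has growth $k>q$. If $q=0$, then $\phi h=0$. Otherwise, for a $q$-simplex $\tau$ of diameter $r\ge1$,
$$\|\phi(h\tau)\|\le C\sum_{s<Ar^m}(r^m/s)^q\min(s,r)^k\le Cr^{k+(m-1)q}.$$
Here we summed the geometric series over $s\le r$ and over $s>r$ separately. Since $mq\le k+(m-1)q$, formula (5) gives the required primitive. ∎

## 4. A power saving above the rank

In §§4–6 the combing is linear-time and $\nu<\infty$. In this section fix $n>\nu$, so $n\ge2$, and use the system of Proposition 2.

Choose one dyadic constant $A$ for all degrees up to $n$. Take it so large that all paths in the definition of $\sigma_\tau$ stop by time $A\operatorname{diam}\tau$. Let $\tau$ be an $n$-simplex and let $T\ge A\operatorname{diam}\tau$ be dyadic. Define
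$$F\colon\mathbb R^n\to G,\qquad F(u)=\sigma_\tau(\lfloor T\operatorname{pr}(u)\rfloor),$$
where $\operatorname{pr}$ is the nearest-point projection to $[0,1]^n$. Since $\sigma_\tau$ is Lipschitz and $\sigma^s_\tau=\sigma_\tau\circ\lambda_s$, we get from (3), for dyadic $K\le T$,
$$d(Fu,Fv)\le C(T|u-v|+1),\qquad S_{T/K}\tau=[F_*E_K]. \tag{6}$$

We use Kirchheim's theorem [Ki, Theorem 2]. *If $g$ is a Lipschitz map from $\mathbb R^n$ to a metric space, then for almost every $u$ there is a seminorm $\mu_u$ such that*
$$d(gv,gw)=\mu_u(v-w)+o(|v-u|+|w-u|)\qquad(v,w\to u).$$

**Lemma 3.** *There is $C_1$ such that for every $\varepsilon>0$ there is $K_1$ with the following property. If $\tau$ is an $n$-simplex and $T\ge\max(K_1,A\operatorname{diam}\tau)$ is dyadic, then there are a dyadic $K\in[1/\varepsilon,K_1]$ and a chain $c\in\mathcal C_n$ with*
$$\partial c=S_{T/K}\partial\tau,\qquad \operatorname{mesh}c\le C_1T/K,\qquad |c|\le\varepsilon K^n .$$

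*Proof.* The constant $C_1$ comes from the construction below and depends only on $n$ and the constant in (6). Suppose the assertion fails for some $\varepsilon$. For each $i$ choose a counterexample $(\tau_i,T_i)$ to the choice $K_1=i$, with associated map $F_i$. The pseudometrics $\rho_i(u,v)=d(F_iu,F_iv)/T_i$ factor through $\operatorname{pr}$ and satisfy
$$\rho_i(u,v)\le C(|u-v|+1/T_i).$$
By the Arzelà–Ascoli argument, a subsequence converges uniformly to a pseudometric $\rho$ with $\rho(u,v)\le C|u-v|$. Apply Kirchheim's theorem to the map from $\mathbb R^n$ to the metric quotient of $(\mathbb R^n,\rho)$.

None of the resulting seminorms $\mu_u$ is a norm. Otherwise, given $N$, take $\theta>0$ small and then $i$ large. The map $a\mapsto F_i(u+\theta a)$ on $\{0,\dots,N\}^n$ would satisfy (1), with $R$ comparable to $\theta T_i$ and $\Lambda$ depending only on $\mu_u$. This contradicts $n>\nu$.

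Fix a dyadic $N\ge1/\varepsilon$, to be chosen below. For dyadic $M$, divide $[0,1]^n$ into $M^n$ equal cubes. Call such a cube $Q$ *good* if the orthogonal projection $p$ onto some affine hyperplane satisfies
$$\rho(v,pv)\le\frac1{NM}\qquad(v\in Q).$$
Let $u$ be a point of differentiability, and choose $w\neq0$ with $\mu_u(w)=0$. The hyperplane $u+w^\perp$ shows that the cubes containing $u$ are good for all large $M$. By dominated convergence, the total volume of the bad cubes tends to zero. Fix $M$ for which at most $M^n/N$ cubes are bad.

Put $K=NM$. Choose $i\ge K$ with $\rho_i\le\rho+1/K$, and write $F=F_i$ and $T=T_i\ge K$. Decompose $E_K=\sum_QE_Q$ according to the cubes. We construct chains $c_Q$ with $\partial c_Q=F_*\partial E_Q$.

For bad $Q$, take $c_Q=F_*E_Q$. Its mass is at most $n!N^n$.

For good $Q$, choose a cubical lattice of spacing $1/K$ in the hyperplane. Let $p'$ be $p$ followed by a nearest-point map to this lattice. Then $d(Fv,Fp'v)\le CT/K$ on $Q$. The $(n-1)$-cycle $p'_*\partial E_Q$ lies in a lattice of rank $n-1$ and has mesh at most $2\sqrt n/K$. By Lemma 1 it bounds a chain $w_Q$ of mesh at most $C/K$ and mass at most $CN^{n-1}$. Take
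$$c_Q=P(Fp',F)\,\partial E_Q+F_*w_Q .$$
Its mass is at most $CN^{n-1}$.

In both cases $c_Q$ has mesh at most $C_1T/K$. By (6), the chain $c=\sum_Q[c_Q]$ has boundary $S_{T/K}\partial\tau_i$. Its mass is at most $CM^nN^{n-1}=CK^n/N$, where $C$ is independent of $N$. For $N\ge C/\varepsilon$ this contradicts the choice of $(\tau_i,T_i)$. ∎

**Proposition 4.** *There are $a\in(0,n)$ and $C$ such that, for every dyadic $s$ and every $n$-simplex $\tau$, the cycle $S_s\partial\tau$ bounds a chain of mesh at most $Cs$ and mass at most $C(1+\operatorname{diam}\tau/s)^a$.*

*Proof.* Fix $s$. For an oriented $(n-1)$-cycle $z$, let $\operatorname{Fill}(z)\in[0,\infty]$ be the least mass of a filling of mesh at most $A^3s$. This quantity is subadditive. For dyadic $T\ge s$ put
$$\Phi(T)=\sup\{\operatorname{Fill}(S_s\partial\tau):A\operatorname{diam}\tau\le T\}.$$
The filling $S_s\tau$ shows that $\Phi(T)\le A(2T/s)^n$. For $w\in\mathcal C_n$ with $A\operatorname{mesh}w\le T$, subadditivity gives
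$$\operatorname{Fill}(S_s\iota\,\partial w)\le|w|\,\Phi(T). \tag{7}$$

Let $\varepsilon>0$, and take $K_1$ from Lemma 3. Suppose $T\ge K_1s$ and $A\operatorname{diam}\tau\le T$. Take $K$ and $c$ from that lemma, and put $t=T/K\ge s$ and $z=S_s\partial\tau$. By (S1),
$$z=\partial\Bigl(c-\sum_{s\le u<t}h_u\partial\tau\Bigr). \tag{8}$$
Since $z$ has mesh at most $As$, (S1) and (S2) also give
$$z-S_s\iota z=\partial\sum_{s\le u<A^2s}h_u\iota z .$$
The last sum has mesh at most $A^3s$ and mass at most $C|z|\le C(T/s)^{n-1}$.

Fix a dyadic $\kappa\ge\max(AC_1,A^2)$. Apply $S_s\iota$ to (8) and use (7) on each term. We obtain
$$\operatorname{Fill}(z)\le\varepsilon K^n\Phi(\kappa t)+C_2\sum_{s\le u<t}(T/u)^{n-1}\Phi(\kappa u)+C_2(T/s)^{n-1}. \tag{9}$$
Here $\kappa$ and $C_2$ are independent of $\varepsilon$ and $s$.

Now choose the parameters in the following order.

- Choose $\varepsilon<1/\kappa$ with $\kappa^n(2\varepsilon+3C_2\sqrt\varepsilon)\le\frac12$. This fixes $K_1$.
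- Choose $a\in[n-\frac12,n)$ with $K_1^{\,n-a}\le2$.
- Put $\Theta=\max(2C_2,A(2K_1)^n)$.

We prove $\Phi(T)\le\Theta(T/s)^a$ by induction on dyadic $T\ge s$. For $T<K_1s$ it follows from the initial bound on $\Phi$. For $T\ge K_1s$ we have $\kappa t<T$, so the induction hypothesis applies in (9). Moreover
$$\sum_{u<t}(u/T)^{a-n+1}\le\sum_{u<t}(u/T)^{1/2}\le3K^{-1/2}\le3\sqrt\varepsilon .$$
Therefore
$$\operatorname{Fill}(z)\le\Theta(T/s)^a\kappa^n\bigl(\varepsilon K^{n-a}+3C_2\sqrt\varepsilon\bigr)+C_2(T/s)^{n-1}\le\Theta(T/s)^a .$$
This completes the induction. Neither $a$ nor $\Theta$ depends on $s$. The proposition follows by taking the least dyadic $T\ge\max(s,A\operatorname{diam}\tau)$. ∎

## 5. Random coarsening

The next lemma is a form of [MPVX, Lemma 2.2]. We include the proof.

**Lemma 5.** *Let $Y$ be a nonempty finite metric space, $\ell=\log(2\,\#Y)$ and $R>0$. There is a random map $\pi\colon Y\to Y$ that moves each point by at most $R$, such that for every set of $q+1$ points of diameter at most $s$,*
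$$\mathbb P(\pi\text{ is injective on this set})\le2\,(2\ell s/R)^q .$$

*Proof.* Let $\xi_p$, $p\in Y$, be independent exponential variables of rate $\lambda=\ell/R$. Let $\pi(y)$ be the almost surely unique $p$ maximizing $\xi_p-d(y,p)$. Comparison with $p=y$ gives $d(y,\pi y)\le\max_p\xi_p$.

Let $y_0,\dots,y_q$ be the given points. We may assume $q\ge1$. Put $Z_p=\xi_p-d(y_0,p)$. The triangle inequality gives $Z_{\pi(y_i)}\ge\max_pZ_p-2s$. So, if the $\pi(y_i)$ are distinct, each of the $q$ largest values of $Z$ exceeds the $(q+1)$st largest by at most $2s$.

Condition on the set $I$ of indices of the $q$ largest values, and on all $Z_p$ with $p\notin I$. Let $\theta$ be the maximum of the latter. The $Z_p$ with $p\in I$ are then independent, each conditioned to exceed $\theta$. By memorylessness, each has density at most $\lambda$. So they all lie in $[\theta,\theta+2s]$ with probability at most $(2\lambda s)^q$.

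Finally, the event $\max_p\xi_p\le R$ has probability at least $1-\#Y\,e^{-\ell}=\frac12$. Conditioning on it at most doubles probabilities and gives the required map. ∎

**Proposition 6.** *Let $n\ge2$ and $0<a<n$. Suppose there are $A\ge1$ and chain maps $U_s\colon\mathcal C_{\le n}\to\mathcal C_{\le n}$, for dyadic $s$, such that:*

- *$U_s$ fixes every $(n-1)$-simplex of diameter at most $s/A$;*
- *for every $n$-simplex $\tau$, the chain $U_s\tau$ has mesh at most $As$ and mass at most $A(1+\operatorname{diam}\tau/s)^a$.*

*Then for every $b>a/\min(1,n-a)$ there is $C$ with the following property. For every $s\ge1$, each cycle $z\in\mathcal C_{n-1}$ of mesh at most $s$ bounds a chain of mesh at most $Cs$ and mass at most $C|z|\log^b(2+|z|)$.*

*Proof.* Assume $z\ne0$. Let $U=U_{s'}$, where $s'$ is dyadic and $As\le s'<2As$, and put $s_1=2A^2s$. Then $Uz=z$. Hence $U$ turns any filling of $z$ into a filling of mesh at most $s_1$. Among the fillings of mesh at most $s_1$, choose one of least mass, and call it $c$.

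Let $Y$ be the vertex set of $c$ and let $\ell=\log(2\,\#Y)$. Then $1\le\ell\le C\log(2+|c|)$. Put $\pi_0=\mathrm{id}$. For $j\ge1$ choose independent random maps $\pi_j$ from Lemma 5, with $R=2^j\ell s_1$. For all $j\ge0$ and $q\le n$, the map $\pi_j$ is injective on a given $q$-dimensional face of a simplex of $c$ with probability at most $C2^{-jq}$.

For $J\ge1$ put
$$w_j=[P(\pi_j,\pi_{j+1})\iota z],\qquad c'=(\pi_J)_*c-\sum_{j=0}^{J-1}w_j .$$
The prism identity gives $\partial c'=z$. Since simplices with repeated vertices vanish,
$$\mathbb E|(\pi_J)_*c|\le C2^{-Jn}|c|.$$
A term $[\pi_jy_0,\dots,\pi_jy_i,\pi_{j+1}y_i,\dots,\pi_{j+1}y_{n-1}]$ of $w_j$ is nonzero only if $\pi_j$ is injective on $y_0,\dots,y_i$ and $\pi_{j+1}$ is injective on $y_i,\dots,y_{n-1}$. These events are independent, so
$$\mathbb E|w_j|\le C2^{-j(n-1)}|z| .$$

The chains $(\pi_J)_*c$ and $w_j$ have mesh at most $C2^J\ell s$ and $C2^j\ell s$ respectively. For every outcome, $Uc'$ is a filling of $z$ of mesh at most $s_1$. By minimality of $c$,
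$$|c|\le\mathbb E|Uc'|\le C_3\ell^a\Bigl(2^{-J(n-a)}|c|+|z|\sum_{j=0}^{J-1}2^{j(a-n+1)}\Bigr),$$
where $C_3$ is independent of $J$.

Take the least $J\ge1$ with $C_3\ell^a2^{-J(n-a)}\le\frac12$. Then $2^J\le C\ell^{a/(n-a)}$. Absorbing the first term into the left side gives
$$|c|\le C|z|\,\ell^aJ\,2^{J\max(0,\,a-n+1)}\le C|z|\,J\,\ell^{a/\min(1,n-a)}\le C|z|\log^b(2+|c|).$$
Since $\log^b(2+|c|)\le C|c|^{1/2}$, this implies $|c|\le C|z|^2$. Substituting that bound into the logarithm finishes the proof. ∎

## 6. Proofs of Theorems A(1) and B

Let $n>\nu$. Put $U_s=S_s\iota$ in degrees below $n$. On an increasing $n$-simplex $\tau$, let $U_s[\tau]$ be the filling given by Proposition 4. These maps satisfy the hypotheses of Proposition 6, so we obtain the following.

**Corollary 7.** *For every $q\ge\nu$ there are $b$ and $C$ such that, for all $s\ge1$, every cycle $z\in\mathcal C_q$ of mesh at most $s$ bounds a chain of mesh at most $Cs$ and mass at most $C|z|\log^b(2+|z|)$.* ∎

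We now use this to improve the subdivision.

**Proposition 8.** *For every $a>\nu$ there is a subdivision system such that, in every degree $q$,*
$$|S_s\tau|+|h_s\tau|\le C_q(1+\operatorname{diam}\tau/s)^a .$$

*Proof.* We construct the system by induction on $q$, proving the bound in degree $q$ with some exponent $a_q<a$. In degrees $q\le\nu$ keep the maps of Proposition 2, with $a_q=q$.

Let $q>\nu$, and let $A$ be the constant in degree $q-1$. As $G$ acts freely on $G^{q+1}$, it suffices to define the maps on orbit representatives $\tau$.

If $s\ge A\operatorname{diam}\tau$, put $S_s\tau=[\tau]$ and $h_s\tau=0$. By (S2) in degree $q-1$, this is compatible with the chain map identity and (S1).

For the remaining $s$, first let $S_s\tau$ be the filling of the $(q-1)$-cycle $S_s\partial\tau$ given by Corollary 7. Once this is done for all $s$, the chain
$$S_{2s}\tau-S_s\tau-h_s\partial\tau$$
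is a $q$-cycle, by (S1) in degree $q-1$. Let $h_s\tau$ be its filling given by Corollary 7.

Properties (S1)–(S3) now hold in degree $q$. Each of the two fillings multiplies the mass bound by at most a constant times a power of $\log(2+\operatorname{diam}\tau/s)$. So any $a_q\in(a_{q-1},a)$ works. ∎

**Proof of Theorem A(1).** Choose $a$ with $\nu<a<k$, and use the system of Proposition 8. Formulas (4) and (5) hold for it, and the cochains $\phi S_1$ and $\psi S_1$ have growth $a$. So (4) proves surjectivity.

If $\phi$ has growth $k$ and $\tau$ has diameter $r\ge1$, then
$$\|\phi(h\tau)\|\le C\sum_{s<Ar}(r/s)^as^k\le Cr^k .$$
For $r=0$ we have $h\tau=0$. Hence the primitive in (5) has growth $k$, which proves injectivity. ∎

**Proof of Theorem B.** Apply Proposition 6 with $n=q+1$ and $U_s=S_s\iota$, using the system of Proposition 8. As $a\downarrow\nu$, we have $a/\min(1,n-a)\to\nu$. So Corollary 7 holds with $b=\nu+\varepsilon$.

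It remains to pass to cellular chains. Both $C^{\rm cell}_*(W)$ and $\mathcal B_*$ are free $\mathbb ZG$-resolutions of $\mathbb Z$. Choose equivariant chain maps $\alpha\colon C^{\rm cell}_*(W)\to\mathcal B_*$ and $\beta$ in the other direction, and an equivariant homotopy $\gamma$ with $1-\beta\alpha=\partial\gamma+\gamma\partial$. By finiteness of orbits, in each degree $\alpha$ and $\gamma$ are $\ell^1$-bounded, the image of $\alpha$ has bounded mesh, and $\beta$ is $\ell^1$-bounded on chains of any given bounded mesh.

Given a cellular $q$-cycle $z$, fill $[\alpha z]$ by a chain $c$ as in Corollary 7. With $\eta$ the reordering homotopy for $\iota[\,\cdot\,]$ from §2,
$$z=\partial\bigl(\beta(\iota c+\eta\alpha z)+\gamma z\bigr).$$
This filling satisfies the stated bound. ∎

## 7. Sharpness: proof of Theorem A(2)

Let $G$ act on $V=\ell^\infty(G\times\mathbb N)$ by left translation. The formula $\phi(\tau)(g,j)=\phi_j(g^{-1}\tau)$ identifies $V$-valued cochains with certain sequences $(\phi_j)$ of real functions on simplices. The $\phi_j$ need not be invariant, but for each $r$ they must be uniformly bounded on simplices of diameter at most $r$. Growth $k$ means that the growth bound holds uniformly in $j$.

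Let $1\le n\le\nu$. Rescaling (1) gives numbers $R_j\ge4^j$ and maps $\varphi_j\colon(2^{-j}\mathbb Z\cap[0,1])^n\to G$ with
$$R_j|u-v|\le d(\varphi_ju,\varphi_jv)\le\Lambda R_j|u-v| .$$
The coordinates of $R_j\varphi_j^{-1}$ are 1-Lipschitz, so they extend to 1-Lipschitz functions on $G$. This gives uniformly Lipschitz maps $p_j\colon G\to\mathbb R^n$ with $p_j\varphi_j(u)=R_ju$. The signed volumes
$$\omega_j(x_0,\dots,x_n)=\tfrac1{n!}\det(p_jx_1-p_jx_0,\dots,p_jx_n-p_jx_0)$$
define an alternating cocycle $\omega$ of growth $n$.

For dyadic $K\le2^j$ put $Q_{j,K}=(\varphi_j)_*E_K$. Its simplices have diameter comparable to $R_j/K\ge1$. Each of them, taken with its sign, contributes the same positive amount to $\omega_j(Q_{j,K})=R_j^n$.

**Failure of surjectivity.** Suppose $\omega=\omega'+\delta\psi$, where $\omega'$ has growth $k<n$. Then $\delta\psi$ has growth $n$. By Theorem C(1) with $m=1$, we may take $\psi$ of growth $n$. Evaluating on $Q_{j,K}$ gives
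$$R_j^n\le CK^n(R_j/K)^k+CK^{n-1}(R_j/K)^n,$$
with $C$ independent of $j$ and $K$. Divide by $R_j^n$ and let $j\to\infty$. We get $1\le C/K$ for all dyadic $K$, a contradiction.

**Failure of injectivity.** Define an alternating $n$-cochain $\psi$ by
$$\psi_j(\tau)=\omega_j(\tau)\log(1+\operatorname{diam}\tau).$$
Let $\tau$ be an $(n+1)$-simplex of diameter $r$ whose faces have diameters $r_i$. Since $\delta\omega_j=0$,
$$\delta\psi_j(\tau)=\sum_i(-1)^i\omega_j(\partial_i\tau)\log\frac{1+r_i}{1+r}.$$
The function $x^n|\log x|$ is bounded on $(0,1]$, so $\delta\psi$ has growth $n$. Its class in ordinary cohomology is zero. Suppose that $\delta\psi=\delta\psi'$ with $\psi'$ of growth $n$. We may take $\psi'$ alternating. Every oriented $n$-cycle is a boundary, so $\psi_j$ and $\psi_j'$ agree on all such cycles.

Let $\lambda$ round coordinates up to $K^{-1}\mathbb Z$, and put $w_K=[P(\lambda,\mathrm{id})\partial E_{2K}]$. By (3), $\partial w_K=[\partial E_{2K}-\partial E_K]$. The chain $w_K$ has mass at most $CK^{n-1}$, and its nonzero simplices have diameter comparable to $1/K$. Consider the cycle
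$$z_j=(\varphi_j)_*\Bigl([E_{2^j}]-[E_1]-\sum_{K<2^j}w_K\Bigr).$$
The growth bound on $\psi'$ gives
$$|\psi'_j(z_j)|\le CR_j^n\Bigl(2+\sum_KK^{-1}\Bigr)\le CR_j^n .$$

As $\omega_j(z_j)=0$, we may compute $\psi_j(z_j)$ with the weight $\log((1+\operatorname{diam}\tau)/R_j)$ in place of $\log(1+\operatorname{diam}\tau)$. The contributions are then as follows:

- $E_{2^j}$ contributes $(-j\log2+O(1))R_j^n$;
- $E_1$ contributes $O(R_j^n)$;
- $w_K$ contributes $O(R_j^nK^{-1}\log(2K))$, which is summable over dyadic $K$.

So $\psi_j(z_j)/R_j^n\to-\infty$, a contradiction. ∎

For $G=\mathbb Z^\nu$ and $n=\nu$, take $\varphi_j(u)=4^ju$ and let $p_j$ be the inclusion into $\mathbb R^\nu$. Then $\omega_j$ and $\psi_j$ are invariant and independent of $j$. So for these groups both failures already occur with trivial coefficients $\mathbb R$.

## 8. A combing of Sol: proof of Theorem C(2)

Let $B=\begin{pmatrix}2&1\\1&1\end{pmatrix}$ and $\Gamma=\mathbb Z^2\rtimes_B\mathbb Z$. This is a cocompact lattice in $\mathrm{Sol}=\mathbb R^2\rtimes\mathbb R$. Give $\mathrm{Sol}$ the left-invariant geodesic metric with length element
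$$e^{-z}|dx|+e^{z}|dy|+|dz|.$$
Write $\langle u\rangle_a$ for the point of $[-a,a]$ nearest to $u$. For $a\ge1$ define
$$r_a(x,y,z)=(\langle x\rangle_a,\langle y\rangle_a,\langle z\rangle_{\log a}).$$

*The maps $r_a$ are uniformly coarsely Lipschitz.* Let $p=(x,y,z)$ and $p'=(x',y',z')$ be at distance at most 1. Then $|z-z'|\le1$, $|x-x'|\le e^{1+z}$ and $|y-y'|\le e^{1-z}$. Put $\bar z=\langle z\rangle_{\log a}$.

If $\bar z\ge z$, then $e^{-\bar z}|\langle x\rangle_a-\langle x'\rangle_a|\le e$. Otherwise $\bar z=\log a$, and the same quantity is at most $a^{-1}\cdot2a=2$. Symmetrically, $e^{\bar z}|\langle y\rangle_a-\langle y'\rangle_a|\le e$. Moving first at height $\bar z$ and then vertically gives $d(r_ap,r_ap')\le2e+1<7$. Subdividing geodesics, we get
$$d(r_ap,r_ap')\le7(d(p,p')+1)\qquad\text{for all }p,p'.$$

*Consecutive maps are uniformly close.* Let $a=\sqrt t$ and $a'=\sqrt{t+1}$ with $t\ge1$. Moving first at height $\langle z\rangle_{\log a}$ and then vertically gives
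$$d(r_ap,r_{a'}p)\le2a(a'-a)+\log(a'/a)\le2 .$$

The map $r_1$ has bounded image. A point within distance $R$ of the origin has $|z|\le R$ and $|x|,|y|\le e^{2R}$, so it is fixed by $r_{\sqrt t}$ for $t\ge e^{4R}$.

Let $\pi\colon\mathrm{Sol}\to\Gamma$ be a nearest-point map. Let $f_0$ be the constant map to the identity element, and put $f_t=\pi\circ r_{\sqrt t}|_\Gamma$ for $t\ge1$. The inclusion of $\Gamma$ is a quasi-isometry, and additive constants can be absorbed because the word metric is integer-valued. So $(f_t)$ is a combing whose paths have at most exponential length.

*A class that is not polynomially bounded.* Since $\det B=1$, the Wang sequence shows that the area class in $H^2(\mathbb Z^2;\mathbb R)$ extends to $\Gamma$. Coboundaries on $\mathbb Z^2$ are symmetric in degree two. Hence, with a suitable normalization, every inhomogeneous cocycle $\phi$ representing the extended class satisfies
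$$\phi(u,v)-\phi(v,u)=\det(u,v)\qquad(u,v\in\mathbb Z^2).$$
Take $u=e_1$ and $v=B^je_1$. Their word lengths in $\Gamma$ are $O(j)$, while the determinant grows exponentially in $j$. So $\phi$ does not have polynomial growth. ∎

Since $\Gamma$ has exponential Dehn function [E], this also shows that a synchronously combable group, with no restriction on the lengths of the paths, need not satisfy a polynomial isoperimetric inequality.
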